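\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Conjecture}{Conjecture}
\newtheorem*{Theorem*}{Theorem}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Hrnp}{\mathcal{H}_r(n,p)}
\newcommand{\Hrrnp}{\mathcal{H}(r,n,p)}

\title{Unconditional Time--Space Hardness of Beating the Greedy Algorithm in Sparse Random Graphs and Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
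In a random $r$-uniform hypergraph with $n$ vertices and large constant average degree, the greedy algorithm finds an independent set that is smaller than the optimum by a factor of $r^{1/(r-1)}$. No efficient algorithm is expected to do better; for $r=2$ this is the sparse form of a problem of Karp. The evidence so far concerns algorithms with a special structure, such as local algorithms and low-degree polynomials.

We prove a lower bound at the conjectured threshold that restricts only the running time $T$ and the memory $S$ of the algorithm. The greedy density can be reached with $T=O(n\log^2 n)$ and $S=O(\log^2 n)$. Exceeding it by a factor of $1+\eps$ requires
\[TS^2>n^{1+1/r-\eps},\]
which for graphs is $n^{3/2-\eps}$. The bound holds for randomized, nonuniform algorithms with random access to the input, even if they are only asked to succeed with probability $\exp(-n^{\eps/10})$. We obtain the same sharp transition for balanced independent sets in $r$-partite hypergraphs, and a tradeoff of the same form for random $r$-SAT. The main step shows that every fast algorithm with small memory is stable in a weak sense, and that this is enough to apply the overlap gap property.
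\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{$r$-uniform hypergraph} consists of a finite set of \emph{vertices} and a family of $r$-element sets of vertices, called \emph{edges}. The case $r=2$ is that of graphs. A set of vertices \emph{spans} the edges that it contains, and it is \emph{independent} if it spans none. Its \emph{density} is the fraction of all vertices that belong to it.

\subsubsection*{Independent Sets in Random Graphs and Hypergraphs}

Karp \cite{Kar76} asked whether a polynomial-time algorithm can improve by a constant factor on the greedy algorithm for independent sets in a random graph. We study the sparse version of this question. Let $\Hrnp$ be the Erd\H{o}s--R\'enyi $r$-uniform hypergraph with $p=d/\binom{n-1}{r-1}$, where the average degree $d$ is a large constant, and put
\[\rho=\left(\frac{1}{r-1}\cdot\frac{\log d}{d}\right)^{1/(r-1)}.\]
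The largest independent set has density $(1+o_d(1))\,r^{1/(r-1)}\rho$, by Frieze \cite{Fri90} for graphs and by Krivelevich and Sudakov \cite{KS98} in general. The greedy algorithm reaches $(1+o_d(1))\rho$. Dhawan and Wang \cite{DW24}, extending results on graphs \cite{GS17,RV17,Wei22}, proved that $\rho$ is the threshold for low-degree polynomials. They conjectured that it is the threshold for all polynomial-time algorithms \cite[Conjecture 1]{DW24}.

These lower bounds come from the \emph{overlap gap property} (OGP). It rules out \emph{stable} algorithms, whose output changes little when the input is perturbed. But an algorithm can be very cheap without being stable. For example, it may hash the entire input in one pass and use the result as its random seed. As far as we know, it had not been excluded that some algorithm with random access to the input finds a nearly maximum independent set in linear time and logarithmic space. We exclude this, and show that the complexity of the problem changes exactly at $\rho$.

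\begin{Theorem*}[Informal version of Theorems~\ref{thm:achieve} and \ref{thm:main}]
Fix $r\ge2$ and $\eps>0$. The following hold in $\Hrnp$ for every sufficiently large constant $d$.
\begin{itemize}
\item An independent set of density $(1-\eps)\rho$ can be found in time $O(n\log^2n)$ and space $O(\log^2 n)$.
\item Every algorithm that finds an independent set of density $(1+\eps)\rho$ in time $T$ and space $S$ satisfies $TS^2>n^{1+1/r-\eps}$.
\end{itemize}
\end{Theorem*}

Thus on random graphs an algorithm with polylogarithmic memory needs time $n^{3/2-o_d(1)}$ to beat the greedy algorithm by any fixed factor. An algorithm with nearly linear running time needs $n^{1/4-o_d(1)}$ bits of memory. No complexity assumption is involved.

\subsubsection*{Balanced Independent Sets and Satisfiability}

In a random $r$-partite hypergraph, the natural task is to find an independent set that meets the parts in prescribed proportions. Its low-degree threshold was found by Perkins and Wang \cite{PW24} for $r=2$ and by Dhawan and Wang \cite{DW24} in general. It too is conjectured to be the threshold for polynomial time \cite[Conjecture 2]{DW24}. We prove both statements of the theorem above for this problem, with arbitrary proportions.

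The method is not tied to independent sets. We also apply it to random $r$-SAT.

\begin{Theorem*}[Informal version of Theorem~\ref{thm:sat}]
Let $r$ be large, and let the clause density be a fixed fraction $a\in(1/2,1)$ of the satisfiability threshold. Every algorithm that prints a satisfying assignment of a random $r$-SAT formula satisfies $TS^2\ge n^{1+1/r-o(1)}$.
\end{Theorem*}

\subsection{Relation to Prior Work}

\paragraph{Lower bounds for restricted algorithms.}
Gamarnik and Sudan \cite{GS17} introduced the OGP to show that local algorithms are suboptimal, and Rahman and Vir\'ag \cite{RV17} found the sharp threshold. The method now covers low-degree polynomials \cite{GJW24,Wei22,BH22,DW24,HS25}, shallow circuits \cite{GJW24}, and online algorithms \cite{GKW25,DDKMS26}. Other work treats the Metropolis process \cite{Jer92,CE15,CMZ23}. Many of these results allow far more time and memory than ours, but each prescribes the form of the computation. Our theorem allows any form, including algebraic methods, which are a well-known exception to predictions based on the OGP (see \cite{HS25}). The two kinds of result are incomparable.

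\paragraph{Time--space tradeoffs.}
Lower bounds for general algorithms with many outputs go back to Borodin and Cook \cite{BC82}. Their method gives bounds up to $TS=\Omega(n^2)$, for instance for sorting \cite{Bea91} and for algebraic problems \cite{Abr91}. McKay and Williams \cite{MW19} obtained a nearly quadratic bound for printing a satisfying assignment, using formulas produced by a reduction.

The Borodin--Cook method cuts the computation into short segments and shows that no segment can print many correct outputs. We keep the segments, but the second step does not apply here. A small independent set is easy to print, and the difficulty lies only in making the outputs of different segments compatible. We know of no earlier superlinear bound in this model for the random problems that we consider.

\paragraph{Sources of the tools.}
We use the pinning lemma of Montanari \cite{Mon08} and Raghavendra and Tan \cite{RT12} (see also \cite{BRS11}), in a form for $r$ variables as in \cite{MR17}. Huang and Sellke \cite{HS25} introduced the idea of combining a positive-correlation inequality along a reversible chain of instances with an OGP that fails only with exponentially small probability. Our forbidden structure for independent sets adapts those of \cite{Wei22,DW24}, and the one for satisfiability adapts the clustering calculation of \cite{MMZ05}. The new ingredient is Proposition~\ref{prop:stable}, which derives a form of stability from bounds on time and space.

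\subsection{The Time--Space Framework}

We use the standard nonuniform model of branching programs, with a generous kind of query.

\begin{Definition}[Programs]
A \emph{deterministic program} has a finite set of states, one of which is initial. Each state is either terminal or specifies the following:
\begin{itemize}
\item a vertex $v$ to query;
\item at most one vertex to print;
\item an arbitrary rule that chooses the next state from the set of all edges containing $v$.
\end{itemize}
The program has \emph{space} $S$ if it has at most $2^S$ states. It has \emph{time} $T$ if it reaches a terminal state within $T$ steps on every input. It \emph{finds} a set $I$ if it prints each vertex of $I$ exactly once, in any order, and prints nothing else. A \emph{randomized program} is a probability distribution over deterministic programs with the given time and space.
\end{Definition}

Consider a random-access machine that runs for $T$ steps with $S\ge\log n$ bits of working memory. Suppose that it can ask for the $j$th edge at any vertex, or whether any given edge is present, and that its output is write-only. Such a machine is a program with time $O(T)$ and space $O(S)$. Computation between queries is free in our model, and so is repeated access to random bits.

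\subsection{Main Results}

\begin{Definition}[The models and their thresholds]\label{def:models}
Let $L=\frac{\log d}{r-1}$.
\begin{itemize}
\item In $\Hrnp$ there is a single part $V_1$ of size $n$. Each $r$-set is an edge independently with probability $p=d/\binom{n-1}{r-1}$. We put $\gamma_1=1$ and $k=\rho n=n(L/d)^{1/(r-1)}$.
\item In $\Hrrnp$ there are parts $V_1,\dots,V_r$ of size $n$. Each $r$-set that meets every part is an edge independently with probability $p=d/n^{r-1}$. Given fixed proportions $\gamma_1,\dots,\gamma_r>0$ with sum $1$ and maximum $\gamma_\star$, we put
\[k=n\left(\frac{\gamma_\star L}{d\prod_i\gamma_i}\right)^{1/(r-1)}.\]
\end{itemize}
In either model, a set $I$ is \emph{$x$-large} if $|I\cap V_i|\ge x\gamma_ik$ for every part $V_i$.
\end{Definition}

In both models $k$ is the low-degree threshold of \cite{DW24}. The first result is the easy direction.

\begin{Theorem}[Achievability]\label{thm:achieve}
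Fix $r\ge2$, one of the two models, and $\eps\in(0,1)$. For every sufficiently large $d$, a deterministic random-access machine with time $O(n\log^2n)$ and space $O(\log^2n)$ finds a $(1-\eps)$-large independent set with probability $1-o(1)$.
\end{Theorem}

Our main result shows that these resources are polynomially insufficient just above $k$.

\begin{Theorem}[Impossibility]\label{thm:main}
Fix $r\ge2$, one of the two models, and $\eps\in(0,1/r]$. There is $d^*$ such that for every $d\ge d^*$ the following holds for all sufficiently large $n$. If a randomized program has time $T$ and space $S\ge\log n$ with
\[TS^2\le n^{1+1/r-\eps},\]
then it finds a $(1+\eps)$-large independent set with probability less than $\exp(-n^{\eps/10})$.
\end{Theorem}

In \emph{random $r$-SAT at density $\alpha$}, each of the $2^r\binom nr$ clauses on $r$ distinct variables among $x_1,\dots,x_n$ is present independently with probability $\alpha n/(2^r\binom nr)$. A query names a literal and returns all clauses containing it. For fixed $a<1$ and large $r$, the formula is satisfiable with high probability at density $a2^r\log 2$ \cite{AP04}.

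\begin{Theorem}[Impossibility for random $r$-SAT]\label{thm:sat}
For each $a\in(1/2,1)$ there is $r_0$ such that the following holds for all $r\ge r_0$, all $\eps\in(0,1/r]$, and all sufficiently large $n$. Suppose that a randomized program has time $T$ and space $S\ge\log n$ with $TS^2\le n^{1+1/r-\eps}$, and that it prints values for $x_1,\dots,x_n$ in this order. Then these values satisfy a random $r$-SAT formula of density $a2^r\log2$ with probability less than $\exp(-n^{\eps/10})$.
\end{Theorem}

\subsection{Proof Overview}

We describe the case of graphs and ignore factors of $n^{O(\eps)}$.

\paragraph{Small space implies stability.}
Cut the computation into $M\approx\sqrt n$ segments of $q\approx T/M$ steps each. Delete each edge of the input $H$ with probability $\eta\ll1/q$, and call the result $H^\circ$. Most segments never see a deleted edge. Their output is therefore determined by $H^\circ$ and by the $S$-bit state in which they start. The states themselves may depend chaotically on the deleted edges.

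Since each state has only $S$ bits, conditioning on about $S$ of them makes the others almost pairwise independent given $H^\circ$. Now add fresh edges to $H^\circ$ to obtain a second input $H'$. With probability about $\exp(-S^2)$, the two runs agree on the chosen states. When they do, a typical segment of the first run and a typical segment of the second look like two segments of the same run, so no edge joins their outputs.

A random graph cannot concentrate many edges on a small fraction of the pairs among $2M$ small sets, provided that $M^2\ll n$. This is the source of the choice of $M$. We conclude that the \emph{union} of the two outputs has average degree bounded independently of $d$.

\paragraph{The overlap gap.}
After $O(1/\eta)$ such perturbations the whole graph has been renewed many times. By reversibility, the event just described holds at every step with probability at least $\exp(-O(S^2/\eta))$. This is $e^{-o(n)}$ when $TS^2\ll n^{3/2}$. On the other hand, a first moment calculation shows that a sequence of $(1+\eps)$-large sets with such sparse consecutive unions exists only with probability $e^{-\Omega(n)}$.

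\subsection{Concluding Remarks}

Our results do not prove the conjectures of \cite{DW24}. They give nothing for algorithms with linear memory, and the time bound is only polynomial. Some such limitation is to be expected. Extending Theorem~\ref{thm:main} to all polynomial $T$, even for $S=O(\log n)$, would separate logarithmic space from NP. The limit of the Borodin--Cook method is quadratic, and it is natural to ask for a bound of that strength.

\begin{Conjecture}
Theorem~\ref{thm:main} remains true, with success probability $o(1)$, under the hypothesis $TS\le n^{2-\eps}$.
\end{Conjecture}

With more than $n^{1/r}$ segments, only a small fraction of the $r$-tuples of segments can be joined by an edge, and pinning gives no information about those tuples. This is the obstacle in our proof. For satisfiability, we expect that the density in Theorem~\ref{thm:sat} can be lowered to order $2^r\log r/r$, as it has been for low-degree polynomials \cite{BH22}.

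\section{Preliminaries}

\subsection{Notation}

Logarithms are natural, and $\Ent$ denotes Shannon entropy. Unless stated otherwise, asymptotic notation refers to $n\to\infty$ with $r$, $d$, $\eps$ and the other constants fixed.

A \emph{sparse model} consists of a vertex set $[N]$ with $n\le N\le rn$, a family of $r$-sets called \emph{potential edges}, and a probability $p=O(n^{1-r})$. Each potential edge is present independently with probability $p$. Both models in Definition~\ref{def:models} are sparse. We identify a hypergraph with its set of edges.

If $X$ is a sum of independent indicators with mean $\mu$, then for all $z,\lambda>0$ the Chernoff bounds give
\begin{equation}\label{eq:chernoff}
\P[X\ge z]\le(e\mu/z)^z,\qquad \P[X\le z]\le\exp\big(\lambda z-(1-e^{-\lambda})\mu\big).
\end{equation}
For $0<u\le N$, the number of subsets of $[N]$ of size at most $u$ is at most $(eN/u)^u$.

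\subsection{Interpolation Paths}

\begin{Definition}\label{def:path}
Let $H$ be drawn from a sparse model and let $\eta\in(0,1)$. Obtain $H^\circ$ by deleting each edge of $H$ independently with probability $\eta$. Given $H^\circ$, draw $H'$ independently from the conditional law of $H$. We call $(H,H')$ an \emph{$\eta$-correlated pair}. The \emph{interpolation path} $H_0,H_1,\dots$ is the stationary Markov chain in which consecutive terms form $\eta$-correlated pairs. We write $\tau=\lceil1/\eta\rceil$.
\end{Definition}

The law of $(H,H')$ is symmetric, and distinct potential edges have independent histories along the path.

\begin{Lemma}\label{lem:renew}
Given $H_0,\dots,H_t$, the potential edges are present in $H_{t+\tau}$ independently, each with probability at least $p/2$.
\end{Lemma}

\begin{proof}
Given $H^\circ$, each potential edge outside $H^\circ$ lies in $H'$ independently with probability $p'=\eta p/(1-p+\eta p)$. Hence each potential edge follows a two-state chain with stationary probability $p$ and second eigenvalue $(1-\eta)(1-p')\in[0,1-\eta]$. From either state, it is present after $\tau$ steps with probability at least $p(1-(1-\eta)^\tau)\ge p/2$.
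\end{proof}

The next lemma is the Blakley--Roy inequality \cite{BR65}. We include its entropy proof.

\begin{Lemma}\label{lem:BR}
Let $\cG$ be a symmetric set of pairs of hypergraphs, and let $g=\P[(H_0,H_1)\in\cG]>0$. For $R\ge1$, the probability that $(H_t,H_{t+1})\in\cG$ for all $0\le t<R$ is at least $g^R$.
\end{Lemma}

\begin{proof}
Let $\pi_2$ be the law of $(H_0,H_1)$, and let $\nu_2$ be this law conditioned on $\cG$. Both are symmetric; let $\pi_1$ and $\nu_1$ be their marginals. Consider the stationary Markov chain with $R$ steps whose consecutive pairs have law $\nu_2$. Its relative entropy with respect to $(H_0,\dots,H_R)$ is
\[R\,D(\nu_2\|\pi_2)-(R-1)\,D(\nu_1\|\pi_1)\le R\log(1/g).\]
This chain is supported on the event in the statement. A law supported on an event of probability $u$ has relative entropy at least $\log(1/u)$, and the lemma follows.
\end{proof}

\subsection{Pinning}

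\begin{Lemma}\label{lem:pin}
Let $X,Y_1,\dots,Y_M$ be finitely valued random variables with $\Ent(Y_i)\le S$ for all $i$, and let $K$ be a positive integer. There is a set $P\subseteq[M]$ with $|P|\le rK$ such that, writing $Y_P=(Y_i)_{i\in P}$, for every $B\subseteq[r]$ we have
\[\frac1{M^r}\sum_{j\in[M]^r}I\big((Y_{j_s})_{s\in B}\,;\,(Y_{j_s})_{s\notin B}\;\big|\;X,Y_P\big)\le\frac{rS}{K}.\]
Here $I(\cdot\,;\cdot\mid\cdot)$ is conditional mutual information.
\end{Lemma}

\begin{proof}
Let $i_1,i_2,\dots$ be independent uniform elements of $[M]$. Let $h_\ell$ be the average over these indices of $\Ent(Y_{i_{\ell+1}}\mid X,Y_{i_1},\dots,Y_{i_\ell})$. Conditioning reduces entropy, so $S\ge h_0\ge h_1\ge\dots\ge0$. Hence $h_\ell-h_{\ell+r}\le S/K$ for some $\ell\in\{0,r,\dots,r(K-1)\}$.

Put $P=\{i_1,\dots,i_\ell\}$ and $j_s=i_{\ell+s}$. By the chain rule, the average of
\begin{equation}\label{eq:tc}
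\sum_{s=1}^r\Ent(Y_{j_s}\mid X,Y_P)-\Ent(Y_{j_1},\dots,Y_{j_r}\mid X,Y_P)
\end{equation}
equals $\sum_{s=0}^{r-1}(h_\ell-h_{\ell+s})\le rS/K$. Fix $i_1,\dots,i_\ell$ so that the average over $j$ is still at most $rS/K$. By subadditivity of entropy, \eqref{eq:tc} bounds the mutual information in the statement for every $B$.
\end{proof}

\section{Small Space Implies Stability}\label{sec:stable}

Throughout this section we fix a sparse model, a constant $0<\theta\le1/(10r)$, and an integer $w=\Theta(n)$. Let $\cA$ be a deterministic program with time $T\ge w$ and space $S\ge2$. Let $\cS$ be a set of hypergraphs such that
\[\P[H\in\cS]\ge\exp(-n^\theta),\]
and such that on each $H\in\cS$ the program finds an independent set $\cA(H)$ of size at most $w$. We say that we are in the \emph{ordered case} if, on each $H\in\cS$, the $j$th vertex printed is $2j-1$ or $2j$. This case is needed only for satisfiability. Define
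\[m=\lceil n^{1/r-\theta}\rceil,\qquad M=2m+1,\qquad q=\lceil T/m\rceil,\qquad b=\lceil w/m\rceil,\qquad \eta=n^{-3\theta}/q.\]
Put $z=31w/\theta$ in general, and $z=2n^{1-\theta/2}$ in the ordered case.

Call a pair $(H,H')$ \emph{good} if $H,H'\in\cS$ and $\cA(H)\cup\cA(H')$ spans at most $z$ edges of $H\cup H'$. This condition is symmetric. Note that $z/w$ does not depend on the average degree.

\begin{Proposition}\label{prop:stable}
For all sufficiently large $n$, uniformly in $\cA$ and $\cS$, an $\eta$-correlated pair is good with probability at least $\exp(-S^2n^{5\theta})$.
\end{Proposition}

We begin with a property of the random hypergraph that does not involve the program. Given sets $W_1,\dots,W_{2M}\subseteq[N]$, say that a tuple $j\in[2M]^r$ \emph{covers} an $r$-set if the $r$-set can be written as $\{v_1,\dots,v_r\}$ with $v_s\in W_{j_s}$ for all $s$. Call the sets $W_i$ \emph{admissible} if each has size at most $b$. In the ordered case we require instead that each lie in an interval of $2b$ integers. Let $z_0=30w/\theta$ in general, and $z_0=n^{1-\theta/2}$ in the ordered case.

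\begin{Lemma}\label{lem:typical}
With probability at least $1-\exp(-2n^\theta)$, the hypergraph $H$ has the following properties.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} Every vertex lies in at most $n^\theta$ edges.
\item\label{T2} For all admissible $W_1,\dots,W_{2M}$ and all $Q\subseteq[2M]^r$ with $|Q|\le n^{-\theta}(2M)^r$, at most $z_0$ edges of $H$ are covered by tuples in $Q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The expected degrees are $O(1)$. By \eqref{eq:chernoff} and a union bound, \ref{T1} fails with probability at most $\exp(-3n^\theta)$.

For \ref{T2}, note that $2Mb\le12w$. In the ordered case we may assume that each $W_i$ is an interval of $2b$ integers. For fixed $W_1,\dots,W_{2M}$ and $Q$, the expected number of covered edges is at most
\[p\,|Q|\,(2b)^r\le p\,n^{-\theta}(24w)^r=O(n^{1-\theta}).\]
There are at most $2^{(2M)^r}=\exp(O(n^{1-r\theta}))$ choices of $Q$.

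In general, \eqref{eq:chernoff} bounds the probability of more than $z_0$ covered edges by $n^{-\theta z_0/2}=n^{-15w}$. There are at most $(N+1)^{2Mb}\le n^{13w}$ choices of the sets $W_i$. So \ref{T2} fails with probability at most $n^{-w}$.

In the ordered case, \eqref{eq:chernoff} gives the bound $e^{-2z_0}$. There are at most $N^{2M}\exp(O(n^{1-r\theta}))\le e^{z_0}$ choices of the intervals and of $Q$. So \ref{T2} fails with probability at most $e^{-z_0}$.

In both cases the total failure probability is at most $\exp(-2n^\theta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Let $\cS^*$ consist of the hypergraphs in $\cS$ that satisfy \ref{T1} and \ref{T2}. By Lemma~\ref{lem:typical},
\[\sigma:=\P[H\in\cS^*]\ge\exp(-2n^\theta).\]
We write $\P$ for the law of the triple $(H,H^\circ,H')$ in Definition~\ref{def:path}. We will construct another law $\nu$ under which $(H,H')$ is usually good, and then compare $\nu$ with $\P$.

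\medskip\noindent\textbf{Step 1: Segments.}
For a state $a$ and a hypergraph $F$, run $\cA$ on $F$ from $a$ until it has taken $q$ steps, has printed $b$ vertices, or has halted. Call this run a \emph{segment}, and let $O(a,F)$ be the set that it prints.

For $H\in\cS$, the run of $\cA$ on $H$ splits into consecutive segments. At most $m$ of them reach the limit on steps, and at most $m$ reach the limit on printing. So there are at most $M$ segments, and we make the number exactly $M$ by appending empty ones. Let $a_i(H)$ be the state in which the $i$th segment starts. Then
\[\cA(H)=\bigcup_{i=1}^MO(a_i(H),H).\]

\medskip\noindent\textbf{Step 2: Most segments do not see the deleted edges.}
For $H\in\cS$ and $H^\circ\subseteq H$, define $Y_i(H,H^\circ)=a_i(H)$ if no vertex queried in the $i$th segment of the run on $H$ lies in an edge of $H\setminus H^\circ$. Otherwise define $Y_i(H,H^\circ)=\bot$. In the first case the segment receives the same answers from $H^\circ$ as from $H$. Therefore
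\begin{equation}\label{eq:intact}
O(Y_i,H^\circ)=O(a_i(H),H)\qquad\text{whenever }Y_i=Y_i(H,H^\circ)\ne\bot.
\end{equation}
Each $Y_i$ takes at most $2^S+1\le e^S$ values.

Under $\nu$, let $(H,H^\circ)$ have its $\P$-law conditioned on $H\in\cS^*$. Given $H$, each edge is still deleted with probability $\eta$. By \ref{T1}, the vertices queried in one segment meet at most $qn^\theta$ edges. Hence
\begin{equation}\label{eq:bot}
\nu[Y_i=\bot]\le\eta qn^\theta=n^{-2\theta}.
\end{equation}

\medskip\noindent\textbf{Step 3: The second input.}
Apply Lemma~\ref{lem:pin} under $\nu$, with $X=H^\circ$ and $K=\lceil Sn^{4\theta}\rceil$. This gives a fixed set $P\subseteq[M]$ with $|P|\le2rSn^{4\theta}$.

We complete the definition of $\nu$ as follows. Given $(H^\circ,Y_P)$, draw $H'$ independently of $H$ from the conditional $\nu$-law of $H$. Put $Y_i'=Y_i(H',H^\circ)$. Then $(H',H^\circ)$ has the same law as $(H,H^\circ)$, and $Y'_P=Y_P$. Moreover, the vectors $Y$ and $Y'$ are independent and identically distributed given $(H^\circ,Y_P)$.

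\medskip\noindent\textbf{Step 4: The union of the outputs spans few edges.}
Call a vector $(y_1,\dots,y_r)$ \emph{bad} if some $y_s$ equals $\bot$, or if some edge of $H^\circ$ can be written as $\{v_1,\dots,v_r\}$ with $v_s\in O(y_s,H^\circ)$ for all $s$. This notion depends only on $H^\circ$.

Let $j\in[M]^r$. If $(Y_{j_1},\dots,Y_{j_r})$ has no entry $\bot$, then by \eqref{eq:intact} all the sets $O(Y_{j_s},H^\circ)$ lie in $\cA(H)$. The set $\cA(H)$ is independent in $H$, and hence in $H^\circ$. So by \eqref{eq:bot}, this vector is bad with probability at most $rn^{-2\theta}$.

For $B\subseteq[r]$, let $Y^{j,B}$ be the vector whose $s$th entry is $Y_{j_s}$ for $s\in B$ and $Y'_{j_s}$ for $s\notin B$. Given $(H^\circ,Y_P)$, its law is the product of the conditional laws of $(Y_{j_s})_{s\in B}$ and $(Y_{j_s})_{s\notin B}$. We compare this product with the conditional law of $(Y_{j_1},\dots,Y_{j_r})$. By Pinsker's inequality, Jensen's inequality and Lemma~\ref{lem:pin}, their total variation distance is at most $\sqrt{rS/(2K)}$ on average over $j$ and $(H^\circ,Y_P)$. Therefore, for every $B$,
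\begin{equation}\label{eq:bad}
\frac1{M^r}\sum_{j\in[M]^r}\nu\big[Y^{j,B}\text{ is bad}\big]\le rn^{-2\theta}+\sqrt{\frac{rS}{2K}}\le2rn^{-2\theta}.
\end{equation}

For $i\in[M]$, let $W_i=O(a_i(H),H)$ and $W_{M+i}=O(a_i(H'),H')$. These sets are admissible, and their union is $\cA(H)\cup\cA(H')$. Let $Q$ be the set of tuples in $[2M]^r$ that cover an edge of $H^\circ$.

A tuple in $[2M]^r$ corresponds to a pair $(j,B)$, where $B$ records which entries refer to the run on $H$. If the tuple lies in $Q$, then $Y^{j,B}$ is bad, by \eqref{eq:intact} and its analogue for $H'$. By \eqref{eq:bad} and Markov's inequality, $|Q|\le n^{-\theta}(2M)^r$ with $\nu$-probability $1-o(1)$. Every edge of $H^\circ$ inside $\cA(H)\cup\cA(H')$ is covered by a tuple in $Q$. Since $H^\circ\subseteq H$, property \ref{T2} shows that there are then at most $z_0$ such edges.

By \ref{T1}, each of $H\setminus H^\circ$ and $H'\setminus H^\circ$ has expected size at most $\eta Nn^\theta\le rn^{1-2\theta}$. So with $\nu$-probability $1-o(1)$, both have size at most $n^{1-\theta}$. As $z_0+2n^{1-\theta}\le z$, we conclude that
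\begin{equation}\label{eq:nugood}
\nu[(H,H')\text{ is good}]=1-o(1).
\end{equation}

\medskip\noindent\textbf{Step 5: Change of measure.}
Define $\omega(H^\circ,y)=\P[H\in\cS^*,\ Y_P=y\mid H^\circ]$. Under $\P$, the hypergraphs $H$ and $H'$ are independent and identically distributed given $H^\circ$. Hence, on the support of $\nu$,
\[\frac{d\nu}{d\P}(H,H^\circ,H')=\frac{1}{\sigma\,\omega(H^\circ,Y_P)}.\]
The vector $Y_P$ takes at most $e^{S|P|}$ values. So for every $x>0$,
\[\nu[\omega(H^\circ,Y_P)<x]=\frac1\sigma\,\E_{\P}\sum_y\omega(H^\circ,y)\,\mathbf 1\{\omega(H^\circ,y)<x\}\le\frac{xe^{S|P|}}{\sigma}.\]
Take $x=\sigma e^{-S|P|}/4$ and combine this with \eqref{eq:nugood}. With $\nu$-probability at least $1/2$, the pair $(H,H')$ is good and $d\nu/d\P\le4e^{S|P|}/\sigma^2$. It follows that
\[\P[(H,H')\text{ is good}]\ge\tfrac18\,\sigma^2e^{-S|P|}\ge\tfrac18\exp\big(-4n^\theta-2rS^2n^{4\theta}\big)\ge\exp(-S^2n^{5\theta}).\qedhere\]
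\end{proof}

\begin{Corollary}\label{cor:path}
Suppose that $TS^2=O(n^{1+1/r-10\theta})$. Fix a positive integer $J$ and let $R=J\tau+1$. Then $R\le n$ for large $n$, and the pairs $(H_t,H_{t+1})$ with $0\le t<R$ are all good with probability at least $\exp(-O(n^{1-\theta}))$.
\end{Corollary}

\begin{proof}
Since $T\ge w\ge m$, we have $q\le2T/m$. Hence $R=O(qn^{3\theta})=O(Tn^{4\theta-1/r})$, and
\[RS^2n^{5\theta}=O(TS^2n^{9\theta-1/r})=O(n^{1-\theta}).\]
Now apply Proposition~\ref{prop:stable} and Lemma~\ref{lem:BR}.
\end{proof}

\section{Independent Sets in $\Hrnp$ and $\Hrrnp$}\label{sec:ind}

We treat the two models together. In this section, constants hidden in $O(k)$ do not depend on $d$, and $n$ is large in terms of $d$.

We have $k=c\,ne^{-L}L^{1/(r-1)}$, where $c>0$ does not depend on $d$. So for large $d$,
\begin{equation}\label{eq:scale}
N/k\le e^L\qquad\text{and}\qquad ne^{-L}\ge k/L^2.
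\end{equation}
We will use three estimates.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For $0<u\le N$, there are at most $\exp(uL+k)$ sets of at most $u$ vertices.
\item\label{F2} If $A$ is $x$-large for a fixed $x\ge1$ and $v\notin A$, then the expected number of edges consisting of $v$ and $r-1$ vertices of $A$ is at least $(1-o(1))xL$.
\item\label{F3} A $1$-large set spans at least $(1-o(1))kL/r$ edges in expectation.
\end{enumerate}
Estimate \ref{F1} follows from \eqref{eq:scale} and the inequality $u\log(ek/u)\le k$. In $\Hrnp$, the other two follow from $p\binom{xk}{r-1}\sim x^{r-1}L$ and $p\binom kr\sim kL/r$. In $\Hrrnp$, they follow from
\begin{equation}\label{eq:partite}
p\prod_{j\ne i}(\gamma_jk)=\frac{\gamma_\star}{\gamma_i}L\ge L\qquad\text{and}\qquad p\prod_j(\gamma_jk)=\gamma_\star kL\ge kL/r.
\end{equation}

\subsection{Proof of the Achievability Result}

Say that a vertex $v\notin A$ is \emph{free over $A$} if no edge consists of $v$ and $r-1$ vertices of $A$. For a fixed set $A$, these events are independent as $v$ varies.

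\begin{proof}[Proof of Theorem~\ref{thm:achieve}]
First consider $\Hrrnp$, and assume that $\gamma_r=\gamma_\star$. For each $i<r$, take the first $\lceil(1-\eps)\gamma_ik\rceil$ vertices of $V_i$, and let $A$ be the union of these sets. The algorithm prints $A$ and all vertices of $V_r$ that are free over $A$. The result is independent. By \eqref{eq:partite}, each vertex of $V_r$ is free with probability at least $e^{-(1-\eps/2)L}$. By \eqref{eq:scale}, the expected number of free vertices is at least $2k$ for large $d$, so there are at least $k$ with high probability. The algorithm uses $O(\log n)$ space and, with high probability, $O(n)$ time.

Now consider $\Hrnp$. Let $A$ be a fixed set of at most $(1-\eps)k$ vertices. Each vertex outside $A$ is free over $A$ with probability at least $e^{-(1-\eps/2)L}$. By \eqref{eq:scale}, the probability that none is free is at most $\exp(-ke^{\eps L/2}/(2L^2))$. By \ref{F1} and a union bound, with high probability every maximal independent set has more than $(1-\eps)k$ vertices.

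It remains to print a maximal independent set. We use the lexicographically first one, and evaluate it recursively as in \cite{NO08}. A vertex $v$ belongs to it unless some edge has largest vertex $v$ and has all its other vertices in the set.

Recursive calls at depth $\ell$ correspond to sequences $v_0,e_1,v_1,\dots,e_\ell,v_\ell$, where $e_i$ is an edge with largest vertex $v_{i-1}$ and $v_i\in e_i\setminus\{v_{i-1}\}$. The expected number of such sequences is at most
\[\binom n{\ell+1}\left(p\binom{n-2}{r-2}\right)^\ell\le n\,\frac{(2rd)^\ell}{\ell!}.\]
So with high probability there are at most $n\log n$ calls in total, and the depth is at most $\log n$. All degrees are also at most $\log n$ with high probability. This gives time $O(n\log^2n)$ and space $O(\log^2n)$. In either model, the algorithm stops if it exceeds its resource bounds.
\end{proof}

\subsection{Forbidden Structures}

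\begin{Proposition}\label{prop:ogp}
Fix one of the two models, $\eps\in(0,1]$, and $Z>0$. There are $J$ and $d^*$ such that the following holds for every $d\ge d^*$ and all sufficiently large $n$. Let $\eta\in(0,1)$ be such that $R=J\tau+1\le n$. With probability at least $1-e^{-k}$, there are no sets $I_0,\dots,I_R$ such that
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} each $I_t$ is $(1+\eps)$-large and has at most $2k$ vertices, and
\item\label{H2} for each $t<R$, the set $I_t\cup I_{t+1}$ spans at most $Zk$ edges of $H_t$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\gamma_0=\min_i\gamma_i$, and put
\[h=\lfloor\eps\gamma_0k/2\rfloor,\qquad J_0=\lceil48/(\eps^2\gamma_0)\rceil,\qquad C=2+J_0,\qquad J=3r(C+2).\]
Removing fewer than $h$ vertices from a $(1+\eps)$-large set leaves a $(1+\eps/2)$-large set. By \eqref{eq:chernoff} with $\lambda=\log(20/\eps)$, a sum $X$ of independent indicators with mean $\mu$ satisfies
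\begin{equation}\label{eq:lower}
\P[X\le Zk]\le\exp\big(-(1-\eps/20)\mu+O(k)\big).
\end{equation}

Suppose that $I_0,\dots,I_R$ satisfy \ref{H1} and \ref{H2}. Put $U_0=I_0$, and perform the following for $j=1,\dots,J_0$. Let $t$ be the least index such that $|I_t\setminus U_{j-1}|\ge h$, and stop if there is none. Since $I_0\subseteq U_{j-1}$, we have $t\ge1$. Choose $B_j\subseteq I_t\setminus U_{j-1}$ of size $h$, and set
\[s_j=t-1,\qquad A_j=I_{t-1}\cap U_{j-1},\qquad U_j=U_{j-1}\cup B_j.\]
By the minimality of $t$, the set $A_j$ is $(1+\eps/2)$-large. Every $U_j$ has at most $Ck$ vertices. By \ref{H2}, the following event holds:
\begin{center}
$\mathcal E_j$: at most $Zk$ edges of $H_{s_j}$ consist of one vertex of $B_j$ and $r-1$ vertices of $A_j$.
\end{center}
We bound the probability of each of the two possible outcomes.

\medskip\noindent\textbf{Case 1: All $J_0$ stages are completed.}
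Fix $U_0$ and all the $s_j$, $A_j$ and $B_j$. The event $\mathcal E_j$ involves only potential edges that lie in $U_j$ but not in $U_{j-1}$. So the events $\mathcal E_j$ are independent. By \ref{F2} and \eqref{eq:lower}, each has probability at most $\exp(-(1+\eps/4)hL+O(k))$.

By \ref{F1}, there are at most $\exp(2kL+k)$ choices of $U_0$. At each stage there are at most $\exp(hL+k)$ choices of $B_j$, at most $2^{Ck}$ choices of $A_j$, and at most $n$ choices of $s_j$. Since $h\ge\eps\gamma_0k/3$, this case has probability at most
\[\exp\big(2kL-J_0\eps hL/4+O(k)\big)\le\exp(-2kL+O(k)).\]

\medskip\noindent\textbf{Case 2: The procedure stops earlier.}
Then there is a set $U$ of at most $Ck$ vertices such that $|I_t\setminus U|<h$ for all $t$. For $\ell=1,\dots,J$, the set $D_\ell=I_{\ell\tau}\cap U$ is $1$-large and spans at most $Zk$ edges of $H_{\ell\tau}$.

Fix $U$ and $D_1,\dots,D_J$, and condition on the path up to time $(\ell-1)\tau$. By Lemma~\ref{lem:renew}, \ref{F3} and \eqref{eq:lower}, the set $D_\ell$ spans at most $Zk$ edges of $H_{\ell\tau}$ with conditional probability at most $\exp(-kL/(3r)+O(k))$. There are at most $\exp(CkL+k)$ choices of $U$, and at most $2^{CJk}$ choices of the sets $D_\ell$. So this case has probability at most
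\[\exp\big(CkL-JkL/(3r)+O(k)\big)=\exp(-2kL+O(k)).\]

For large $d$, the two bounds sum to at most $e^{-k}$.
\end{proof}

\subsection{Proof of the Intractability Result}

\begin{proof}[Proof of Theorem~\ref{theorem-main-ref}]\end{proof}
\noindent\emph{Proof of Theorem~\ref{thm:main}.}
Let $\theta=\eps/10$ and $Z=62/\theta$. Take $J$ and $d^*$ from Proposition~\ref{prop:ogp}, and fix $d\ge d^*$. Suppose that a program as in the theorem succeeds with probability at least $\exp(-n^\theta)$. By averaging over its randomness, we may assume that it is deterministic.

Add counters so that it prints only the first $\lceil(1+\eps)\gamma_ik\rceil$ of its vertices in each part $V_i$. Call the new program $\cA$. It has time $T$ and space $S+O(\log n)=O(S)$. Let $\cS$ be the set of inputs on which the original program succeeds. On these inputs, $\cA$ finds a $(1+\eps)$-large independent set of size
\[w=\sum_i\lceil(1+\eps)\gamma_ik\rceil\le2k.\]
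In particular $T\ge w$. We are therefore in the setting of Section~\ref{sec:stable}, with $z=31w/\theta\le Zk$.

By Corollary~\ref{cor:path}, with probability at least $\exp(-O(n^{1-\theta}))$ all consecutive pairs among $H_0,\dots,H_R$ are good. In that event the sets $I_t=\cA(H_t)$ satisfy \ref{H1} and \ref{H2}. By Proposition~\ref{prop:ogp}, such sets exist with probability at most $e^{-k}=e^{-\Omega(n)}$. This is a contradiction for large $n$. \qed

\section{Random $r$-SAT}

Label the two literals of $x_j$ by $2j-1$ and $2j$. We identify an assignment with its set of true literals, and a clause with the set of negations of its literals. A random formula is then a sparse model on $[2n]$, and an assignment violates exactly the edges that it spans. At density $a2^r\log2$, a fixed assignment spans $\mu_0=an\log2$ edges in expectation. The \emph{distance} between two assignments is the number of variables on which they differ.

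\subsection{Forbidden Structures}

\begin{Proposition}\label{prop:ogpsat}
For each $a\in(1/2,1)$ there is $r_0$ such that the following holds for $r\ge r_0$. Let $z=o(n)$, and let $\eta$ be such that $R=16\tau+1\le n$. With probability $1-e^{-\Omega(n)}$, there are no assignments $I_0,\dots,I_R$ such that $I_t\cup I_{t+1}$ spans at most $z$ edges of $H_t$ for every $t<R$.
\end{Proposition}

\begin{proof}
Choose $\beta\in(0,1/2)$ whose binary entropy is at most $(2a-1)/4$ bits. Choose $r_0$ such that $(1-\beta)^{r_0}\le(2a-1)/4$. Then at most $2^{(2a-1)n/4+o(n)}$ assignments lie within distance $\lceil\beta n\rceil$ of a given one. By \eqref{eq:chernoff} with $\lambda$ tending slowly to infinity, a sum of independent indicators with mean $\mu=O(n)$ is at most $z$ with probability at most $e^{-\mu+o(n)}$.

Suppose that $I_0,\dots,I_R$ are as in the statement.

\medskip\noindent\textbf{Case 1: Some $I_t$ is at distance at least $\beta n$ from $I_0$.}
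Take the least such $t$. Changing $I_{t-1}$ into $I_t$ one variable at a time, we meet an assignment $I\subseteq I_{t-1}\cup I_t$ at distance exactly $\lceil\beta n\rceil$ from $I_0$. The set $I_0$ spans at most $z$ edges of $H_0$, and $I$ spans at most $z$ edges of $H_{t-1}$.

For fixed $t$, $I_0$ and $I$, at least a fraction $1-(1-\beta)^r$ of the potential edges inside $I$ are not inside $I_0$. So both events hold with probability at most $\exp(-(2-(1-\beta)^r)\mu_0+o(n))$. Summing over $t$, $I_0$ and $I$ bounds the probability of this case by
\[2^{\,n\left(1+(2a-1)/4-2a+(2a-1)/4\right)+o(n)}=2^{-(2a-1)n/2+o(n)}.\]

\medskip\noindent\textbf{Case 2: Every $I_t$ is within distance $\beta n$ of $I_0$.}
For $\ell=1,\dots,16$, the assignment $I_{\ell\tau}$ spans at most $z$ edges of $H_{\ell\tau}$. For a fixed assignment, Lemma~\ref{lem:renew} shows that this has probability at most $2^{-an/2+o(n)}$ given the path up to time $(\ell-1)\tau$. Summing over $I_0$ and the sixteen assignments $I_{\ell\tau}$ bounds the probability of this case by
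\[2^{\,n+16\left((2a-1)/4-a/2\right)n+o(n)}=2^{-3n+o(n)}.\qedhere\]
\end{proof}

\subsection{Proof of the Intractability Result}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Let $\theta=\eps/10$, and suppose that a program as in the theorem succeeds with probability at least $\exp(-n^\theta)$. We may again assume that it is deterministic. Let $\cS$ be the set of formulas on which it succeeds. We are in the ordered case of Section~\ref{sec:stable}, with $w=n$ and $z=2n^{1-\theta/2}=o(n)$. By Corollary~\ref{cor:path} with $J=16$, the assignments $I_t=\cA(H_t)$ form the structure in Proposition~\ref{prop:ogpsat} with probability at least $\exp(-O(n^{1-\theta}))$. This contradicts that proposition for large $n$.
\end{proof}

\end{document}
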